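\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cork}{cork}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\F}{\mathbb F}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sc}{\mathcal S}
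\newcommand{\Shat}{\check{\mathcal S}}
\newcommand{\Sd}{\mathsf S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Lbar}{\overline{\Lambda}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\WW}{\mathbb W}
\newcommand{\VV}{\mathbf V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\HH}{\mathrm H}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Nrd}{\mathrm{Nrd}}

\title{On the image of Scholze's functor for $\GL_2(\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge 5$ and let $D$ be the quaternion division algebra over $\Qp$. We determine which irreducible Banach space representations of $D^\times$ occur in Scholze's $p$-adic Jacquet--Langlands correspondence. Out of the principal units of $\F_{p^2}((t))$ we build one $D^\times$-module, which depends only on a central character, and we show that an infinite dimensional irreducible representation occurs if and only if it is dual to a stable lattice in this module. In particular, modulo any power of $p$ and up to finite groups, the correspondence does not depend on the Galois representation. No genericity assumption is made.
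\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p\ge 5$, let $G=\GL_2(\Qp)$ and let $D$ be the quaternion division algebra over $\Qp$. Our coefficients lie in a finite extension $L$ of $\Qp$, with integers $\OO$, uniformizer $\varpi$ and residue field $k\supset \F_{p^2}$.

Scholze \cite{scholze} has used the Lubin--Tate tower to define functors $\Sc^i$, $0\le i\le 2$. They turn admissible smooth representations of $G$ on $\OO$-torsion modules into admissible smooth representations of $D^\times$ with a commuting action of the Galois group $G_{\Qp}$. In the limit, an admissible unitary Banach space representation $\Pi$ of $G$ yields such a representation $\Shat^1(\Pi)$ of $D^\times$. Pa\v{s}k\={u}nas \cite{cons} proved that $\Shat^1(\Pi)$ has $\delta$-dimension one for most $\Pi$ attached to residually reducible Galois representations, and thereby found irreducible representations of $D^\times$ of $\delta$-dimension one. He asked for a direct construction of them, and Hansen and Mann \cite{HM} ask a similar question in characteristic $p$. A good deal has been learned since about the size of $\Shat^1(\Pi)$, see subsection \ref{earlier}. As far as we know, however, there has been no such construction, and no description of the representations of $D^\times$ which occur. In this paper we give both.

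For $G$, Colmez's construction \cite{colmez} starts from the $(\varphi,\Gamma)$-module of a Galois representation. For $D^\times$ it turns out that one does not need to start from a Galois representation at all. Let $H$ be the formal group of height two over $\F_p$ with $[p](t)=t^{p^2}$. Its automorphism group over $\F_{p^2}$ is $\OO_D^\times$, which therefore acts on the local field $E=\F_{p^2}((t))$. The action extends to $D^\times/p^{\mathbb Z}$, if we let the Frobenius endomorphism of $H$ fix $t$ and act non-trivially on $\F_{p^2}$. Let $\zeta:\Qp^\times\to\OO^\times$ be a continuous character. After an unramified twist we may assume that $\zeta(p)=1$. We let
$$\cA\subset \Hom^{\mathrm{cont}}\bigl(1+t\F_{p^2}[[t]],\,L/\OO\bigr)$$
be the submodule on which the centre of $D^\times$ acts by $\zeta$.

We call two admissible smooth representations \textit{commensurable} if they become isomorphic in the quotient category by the representations of finite cardinality. Let $\VV$ be Colmez's functor.

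\begin{thm}\label{thm_A}
If $\pi$ is a smooth $k$-representation of $G$ of finite length with central character $\zeta$, then $\Sc^1(\pi)$ is commensurable with $\cA[\varpi]^{\oplus r}$, where $r=\dim_k\VV(\pi)$. If $\pi=\Theta/\varpi$ for the unit ball $\Theta$ of a unitary Banach space representation with central character $\zeta$, then $\Sc^1(\Theta/\varpi^n)$ is commensurable with $\cA[\varpi^n]^{\oplus r}$ for all $n\ge1$.
\end{thm}

Thus the supersingular representations and the principal series, whatever their Serre weights, lead to the same representation of $D^\times$ up to multiplicity and finite dimensional pieces. Deforming them does not change this.

The dependence on the Galois representation is the choice of a lattice. The Pontryagin dual of $\cA[\varpi^n]$ is a finitely generated module over an Iwasawa algebra $\Lambda$ with radical $\mm$. We put
$$\cM:=\varprojlim_n\ \varinjlim_j\ \Hom_\Lambda\bigl(\mm^j,\cA[\varpi^n]^\vee\bigr).$$
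For the group $\Zp$ the same recipe would turn $\OO[[x]]$ into the $p$-adic completion of $\OO((x))$. A \textit{lattice} in $\cM$ is a non-zero finitely generated $\Lambda$-submodule $\cL$ such that $\cM/\cL$ has no $\OO$-torsion. Our main result is the following.

\begin{thm}\label{thm_B}
Let $\mathrm B$ be an infinite dimensional, absolutely irreducible, admissible unitary $L$-Banach space representation of $D^\times$ with central character $\zeta$ and unit ball $\mathrm B^0$. The following are equivalent:
\begin{itemize}
\item[(i)] after a finite extension of $L$, $\mathrm B$ is a subquotient of $\Shat^1(\Pi)$ for an absolutely irreducible admissible unitary Banach space representation $\Pi$ of $G$;
\item[(ii)] $\mathrm B^0/\varpi$ is commensurable with $\cA[\varpi]$;
\item[(iii)] the dual of $\mathrm B$ is isomorphic to $\cL[1/p]$ for a lattice $\cL$ in $\cM$.
\end{itemize}
\end{thm}

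Part (iii) is the direct construction. Part (ii) says that whether $\mathrm B$ comes from a Galois representation is decided by its reduction modulo $\varpi$, and even by this reduction up to finite dimensional pieces. The theorem may be seen as the counterpart for $D^\times$ of the description of the image of Colmez's functor in \cite{image}.

On the way we obtain a semisimple mod $p$ Langlands correspondence for $D^\times$. A \textit{lattice} in $\Mbar:=\cM/\varpi$ is a non-zero finitely generated submodule. An example is the image $M_0$ of $\cA[\varpi]^\vee$. We will see that the intersection of two lattices has finite index in both. If $\theta$ is a two dimensional irreducible $k$-representation of $D^\times$, we let $\ind_\theta(M)$ be the multiplicity of $\theta$ in $M/(M\cap M_0)$ minus its multiplicity in $M_0/(M\cap M_0)$. We say that $M$ is \textit{balanced} if $\ind_\theta(M)=0$ for all $\theta$ and $M$ has no one dimensional quotient.

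\begin{thm}\label{thm_C}
The functor $\Sc^1$ induces a bijection between the isomorphism classes of semisimple representations $G_{\Qp}\to\GL_2(\overline k)$ with the determinant corresponding to $\zeta$, and the balanced lattices in $\Mbar$, defined over finite extensions of $k$.
\end{thm}

Let us explain the proofs. The geometric input is that, for a principal series $\pi_0$, one can calculate the compactly supported cohomology of Drinfeld's half plane with coefficients in $\Sc(\pi_0)\otimes\OO^+/p$. Up to finitely many representations in the block of $\pi_0$, the answer is a Gelfand--Graev representation, which knows nothing about $\pi_0$ except its central character. It follows that for $\pi$ in another block the tensor product of $\Sc^1(\pi_0)$ and $\Sc^1(\pi)$, suitably twisted, has invariants of dimension $\dim\VV(\pi)$ and no higher cohomology. Local duality converts an invariant tensor into a morphism in the quotient category, and the vanishing of $H^1$ into rigidity. Flatness of the image of an injective envelope, which is an idea used in \cite{cons}, then shows that these morphisms are isomorphisms. This gives Theorem \ref{thm_A}.

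To prove Theorem \ref{thm_C} we show that the balanced lattices with a quotient $\theta$ inject into a projective line, and we count the Galois representations. Finally, we show that there is no obstruction to deforming the Galois representation together with the lattice. This gives Theorem \ref{thm_B}.

We do not claim that every irreducible representation of $D^\times$ of $\delta$-dimension one satisfies (ii). Nor do we give a formula for the lattice in terms of a $(\varphi,\Gamma)$-module.

\subsection{Completed cohomology}
Under the assumptions of \cite[Thm.\,1.4]{cons} a Hecke eigenspace in the completed cohomology of Shimura curves ramified at $p$ is a finite direct sum of copies of some $\Shat^1(\Pi)$. So, up to an unramified twist, each of its infinite dimensional absolutely irreducible subquotients is dual to a lattice in $\cM$. This applies to the representations of \cite[Thm.\,1.5]{cons}, for which the question of a direct construction was raised.

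\subsection{Earlier work}\label{earlier}
Dospinescu, Pa\v{s}k\={u}nas and Schraen \cite{DPS} bound the dimension of $\Shat^1(\Pi)$ for all non-ordinary $\Pi$, and prove finite length for most Hodge--Tate--Sen weights. For generic $\bar\rho$, Hu and Wang \cite{HW1,HW2} decompose $\Sc^1(\pi(\bar\rho))$ as $\bar\rho(-1)\otimes\mathrm{JL}(\bar\rho)$ and determine the graded module of $\mathrm{JL}(\bar\rho)^\vee$. Again in the generic case, Liu and Wang \cite{LW} prove finite length, and Xiao \cite{xiao} proves irreducibility modulo the locally algebraic vectors. Li, Su and Wu \cite{LSW} describe the locally analytic vectors for de Rham representations of global origin.

The work closest to ours is that of Tang \cite{tang}. For generic $\bar\rho$ he shows that the self-extension groups of $\mathrm{JL}(\bar\rho)$ have dimensions $1,3,3$. His proof uses local duality and a module of Laurent series, and produces a rigid submodule of finite codimension. Our Corollary \ref{transversal} finds the same Euler characteristic for two different residual representations, by an unrelated method. It is the comparison of different residual representations that makes a description of the image possible.

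\subsection{Outline}
Section \ref{notation} collects the results which we use. Section \ref{geom} contains all the geometry. In section \ref{flat} we prove Theorem \ref{thm_A}. In section \ref{lattices} we prove Theorem \ref{thm_C}; the only global argument of the paper is Lemma \ref{global}. Theorem \ref{thm_B} is proved in section \ref{main}.

\section{Notation}\label{notation}

Let $K=\GL_2(\Zp)$, let $B$ be the upper triangular Borel subgroup of $G$, let $N$ be its unipotent radical and let $\omega(x)=x|x| \bmod p$. Let $D^1$ be the kernel of the reduced norm. Unless we say otherwise, representations of $G$ and $D^\times$ have central character $\zeta$, and Ext-groups of $k$-representations are formed among the smooth $k$-representations with this central character. Our assertions can be checked after a finite extension of $L$, and we enlarge $L$ when necessary. In particular, the irreducible representations which we pick are absolutely irreducible.

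We turn right actions into left actions by the main involutions of $D$ and $M_2(\Qp)$. Duals then have central character $\zeta$ again. An irreducible smooth $k$-representation of $D^\times$ is either a character $\eta\circ\Nrd$ or has dimension two, and is isomorphic to its dual. The letter $\theta$ always denotes a two dimensional one. It is determined by its restriction to $\F_{p^2}^\times$, and we write $\theta_i$ if this restriction consists of $a\mapsto a^i$ and $a\mapsto a^{pi}$.

\subsection{Iwasawa modules}
Let $\Lambda$ be the completed group algebra of $D^\times$ over $\OO$ with central character $\zeta$, and let $\Lbar=\Lambda/\varpi$. Since $p\ge5$, the group $D^\times/\Qp^\times$ is an orientable Poincar\'e group of dimension $3$, and $\Lbar$ is Auslander regular of dimension $3$. We refer to \cite{venjakob} for dimension theory and local duality. The word \textit{finite} refers to cardinality.

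For complexes of smooth $k$-representations we put
$$\langle\tau,\tau'\rangle:=R\Gamma(D^\times/\Qp^\times,\ \tau\otimes_k\tau'\otimes\zeta^{-1}\circ\Nrd).$$
Let $\DD$ denote Kohlhaase's derived smooth duality \cite{kohlhaase}, for either group. If $\tau$ is admissible then Poincar\'e duality and local duality give
\begin{equation}\label{PD}
\Ext^i(\tau',\tau)\cong H^{3-i}\langle\tau',\DD\tau\rangle^\vee,\qquad
\DD^i\tau\cong H^i_\mm(\tau^\vee)\cong\Ext^{3-i}_{\Lbar}(\tau^\vee,\Lbar)^\vee .
\end{equation}
The first formula also holds for bounded complexes.

Let $M$ be a finitely generated $\Lambda$-module of dimension at most one, killed by a power of $\varpi$, and put $M^\loc=\varinjlim_j\Hom_\Lambda(\mm^j,M)$. There is an exact sequence
\begin{equation}\label{loc}
0\to H^0_\mm(M)\to M\to M^\loc\to H^1_\mm(M)\to0.
\end{equation}
As $H^i_\mm(M)=0$ for $i\ge2$, the functor $M\mapsto M^\loc$ is exact. It kills precisely the finite modules, and $\Ext^i(F,M^\loc)=0$ for all finite $F$ and all $i$. The group $\Hom(M',M^\loc)$ is the group of morphisms in the quotient category by the finite modules. In that category $M$ has finite length.

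If $M$ is killed by $\varpi$ we let $\check M=\Ext^2_{\Lbar}(M,\Lbar)$. This module has no non-zero finite submodule, and $M\mapsto\check M$ is a duality on the modules with this property. An inclusion $M\subset M'$ of such modules with finite quotient $F$ gives an exact sequence
\begin{equation}\label{dual_incl}
0\to\check M'\to\check M\to F^\vee\to0 .
\end{equation}

\subsection{Representations of $\GL_2(\Qp)$}
Let $r(\pi)$ be the length of $\VV(\pi)$ over $\OO$. It is $0$ for a character, $1$ for a twist of the Steinberg representation or a principal series, and $2$ for a supersingular representation. Principal series may be reducible. By \cite[\S5]{kohlhaase}, if $\pi$ is a principal series or supersingular then $\DD\pi=\check\pi[-1]$. Here $\check\pi$ is supersingular if $\pi$ is, and
$$\check\pi=\Ind_B^G(\chi_2\omega\otimes\chi_1\omega^{-1})\quad\text{if}\quad\pi=\Ind_B^G(\chi_1\otimes\chi_2).$$
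A block consists either of one supersingular representation, or of the constituents of $\pi\oplus\check\pi$ for a principal series $\pi$. The blocks correspond bijectively to the semisimple Galois representations in Theorem \ref{thm_C}.

An irreducible representation is \textit{non-special} if it is a principal series or supersingular. Every block contains one. A principal series $\pi$ is \textit{generic} if $\pi$ and $\check\pi$ are irreducible and not isomorphic.

Let $\pi$ be non-special, let $\widetilde I$ be its injective envelope among the locally admissible $\OO$-torsion representations, and let $I=I_\pi=\widetilde I[\varpi]$. Let $(\cZ,\mm_\cZ)$ be the centre of the block and let $R=\cZ/\varpi$. We need the following results of \cite[\S\S5, 6, 8--10]{image}, see also \cite[Lem.\,5.8]{cons}.
\begin{itemize}
\item[(P1)] $\widetilde I$ is $\varpi$-divisible and $\widetilde I[\mm_\cZ]$ has finite length. The representation $I$ is injective among all smooth $k$-representations of $G$, and of $K$. The ring $\cZ$ is complete and noetherian, $R$ is a domain of dimension $3$, and $\VV(I)^\vee$ is a torsion free $R$-module.
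\item[(P2)] If $\pi$ is generic or supersingular, then $\cZ\cong\OO[[x_1,x_2,x_3]]$, the module $\widetilde I^\vee$ is $\cZ$-flat, and each member of the block occurs once in $\widetilde I[\mm_\cZ]$. In the supersingular case the block is equivalent to the category of discrete $\cZ$-modules.
\end{itemize}
For irreducible $\sigma$, the module $\Hom_K(\sigma,I)^\vee$ is zero or finitely generated and Cohen--Macaulay of dimension one over $R$, see the proof of \cite[Lem.\,5.10]{cons}. We fix $f\in\mm_\cZ$ which is regular on all of these modules. Then
\begin{itemize}
\item[(P3)] $f$ is surjective on $I$, and each $I[f^n]$ is admissible and $K$-injective.
\end{itemize}

\subsection{Scholze's functor}
We write $\Sc(\pi)$ for the complex with cohomology $\Sc^i(\pi)$, normalized so that it has the same central character as $\pi$, and we let
$$\Sd(\pi):=\Sc^1(\pi)^\vee .$$
The functor extends to locally admissible representations by direct limits, and $\Shat^1(\Pi)$ is defined in \cite[\S3]{cons}. The group $D^1$ acts trivially on $\Sc^0(\pi)$, which vanishes if $\pi^{\SL_2(\Qp)}=0$, \cite[Prop.\,4.7]{scholze}. If $\pi$ is a principal series then $\Sc^2(\pi)=0$, \cite{ludwig,JL}. For admissible $\pi$ over $k$, Hansen and Mann \cite[Thm.\,1.2]{HM} prove that
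\begin{equation}\label{HM}
\DD\,\Sc(\pi)\cong\Sc(\DD\pi)[2].
\end{equation}

\section{Geometric part}\label{geom}

Let $C=\mathbb C_p$, let $X$ be the Fargues--Fontaine curve and let $\infty$ be its point given by $C$. Let $\cH$ be the stack over $C$ of modifications $\cE_0\subset\cE$ of degree one at $\infty$, where $\cE_0$ is pointwise trivial of rank two and $\cE$ is pointwise isomorphic to $\OO_X(1/2)$. By \cite{SW} we have $\cH=[\PP^1/D^\times]=[\Omega/G]$, where $\Omega=\PP^1\setminus\PP^1(\Qp)$. If $h_G$ and $h_D$ are the maps from $\cH$ to the classifying stacks of $G$ and $D^\times$, then $\Sc=Rh_{D*}h_G^*$. Since $\det\cE=(\det\cE_0)(\infty)$, twisting $\pi$ by $\eta\circ\det$ twists $\Sc(\pi)$ by $\eta\circ\Nrd$. By Lubin--Tate theory it twists the Galois action by $\eta^{\pm1}$, with a fixed sign which will not matter.

\subsection{Principal series and local units}
Let $V=\Qp^2$. For any character $\delta$, the representation $\Ind_B^G(\delta\otimes1)$ is the $\delta$-eigenspace of the centre in the smooth functions on $V\setminus0$. A non-zero section of $\OO_X(1/2)$ vanishes nowhere, and so lies in exactly one modification $\cE_0$. The sections of $\OO_X(1/2)$ form the universal cover of $H$. Hence, as in the appendix to \cite{JL},
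\begin{equation}\label{W}
\Sc(\Ind_B^G(\delta\otimes1))=R\Gamma(W_C,\delta),\qquad W:=\Spd\Fpbar((t))/\Qp^\times .
\end{equation}

\begin{prop}\label{units}
Let $A$ be a finite $\OO$-algebra and let $\pi=\Ind_B^G(\chi_1\otimes\chi_2)$ with $\chi_1,\chi_2:\Qp^\times\to A^\times$.
\begin{itemize}
\item[(i)] $G_{\Qp}$ acts on $\Sc^1(\pi)$ by $\chi_2^{\pm1}$, times a character depending only on $\zeta$.
\item[(ii)] If $A=\OO/\varpi^n$, $\chi_1=\zeta$ and $\chi_2=1$, then there is a map $\Sc^1(\pi)\to\cA[\varpi^n]$, whose kernel and cokernel are finite and have only characters as constituents.
\item[(iii)] If $A=k$, and $\chi_1\omega^{-i}$ and $\chi_2$ are unramified with $1\le i\le p-2$, then $\Sc^1(\pi)$ contains $\theta_i$.
\end{itemize}
\end{prop}
\begin{proof}
After twisting we may assume that $\chi_2=1$, and we write $\delta=\chi_1$. Up to the absolute Frobenius, the $\Zp^\times$-torsor $(\Spd\Fpbar((t))/p^{\mathbb Z})_C$ over $W_C$ is the Fargues--Fontaine curve for the field $E$. Its fundamental group is the absolute Galois group of $E$, by \cite[Thm.\,8.6.1]{FF} or by Drinfeld's lemma \cite[Lecture 16]{SW}. So $W$ and $W_C$ have the same finite \'etale covers, and $\Sc^1(\pi)=H^1(W,\delta)$.

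Up to a central twist, the Galois action comes from letting $\infty$ vary in $\mathrm{Div}^1$. The space in \eqref{W} then varies in the constant family $W\times\mathrm{Div}^1$. All classes come from $W$, so they are invariant. This proves (i).

In (ii) we have $\delta(p)=1$. By the Hochschild--Serre sequence for $\Zp^\times$ and local class field theory, $\Sc^1(\pi)$ surjects onto the $\zeta$-eigenspace in $\Hom^{\mathrm{cont}}(E^\times,A)$ with kernel $H^1(\Zp^\times,\delta)$. Restriction to the principal units has kernel in $A$ and cokernel in $H^1(\Zp^\times,\delta)$. These groups are finite, and $D^1$ acts trivially on them.

In (iii) the cohomology of $\Qp^\times$ with values in $\delta$ vanishes. So $\Sc^1(\pi)$ is the $\delta$-eigenspace in $H^1(\Fpbar((t)),\F_p)\otimes_{\F_p} k$. By Artin--Schreier theory the latter contains $\Fpbar t^{-i}\otimes_{\F_p} k$. The pro-$p$ radical of $\OO_D^\times$ fixes $t$ modulo $t^p$, and hence acts trivially on this subspace. An element $a\in\F_{p^2}^\times$ acts on $\Fpbar t^{-i}$ by $a^i$, and $p$ acts by the $p^2$-Frobenius or its inverse. By Lang's theorem the $\delta$-eigenspace is free of rank one over $\F_{p^2}\otimes_{\F_p} k$, and so it is $\theta_i$.
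\end{proof}

\subsection{The Gelfand--Graev representation}
We use the six functors for almost $\OO^+/p$-modules of Mann \cite{mann}, extended in \cite{HM} to quotients by $p$-adic Lie groups, with coefficients in $k$. For a $k$-vector space $Y$ we write $Y_{\OO_C}=Y\otimes_{\F_p}\OO_C/p$. By the primitive comparison theorem of \cite{scholze,HM} we have $h_{D!}h_G^*\pi_{\OO_C}=\Sc(\pi)_{\OO_C}$ for locally admissible $\pi$.

Let $Z_0\subset\Qp^\times$ be the common kernel of all characters with values in $k^\times$. Its index is prime to $p$. We divide $G$ and $D^\times$ by $Z_0$, also in the presentations of $\cH$, and let $\Gbar=G/Z_0$. Fixing a central character then amounts to taking a direct summand. For a group $\Gamma$ we write $R\Gamma_c(\Gamma,-)$ for the $!$-pushforward from its classifying stack. We put
$$\cT:=h_{G!}h_D^*,\qquad \langle\pi',\pi\rangle_G:=R\Gamma_c(\Gbar,\ \pi'\otimes\pi\otimes\zeta^{-1}\circ\det).$$
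The scalars of the arguments are extended to $\OO_C/p$ when needed. The projection formula gives
\begin{equation}\label{adj}
\langle\tau,\Sc(\pi)\rangle_{\OO_C}\cong\langle\cT\tau,\pi\rangle_G .
\end{equation}

\begin{lem}\label{sharp}
Let $\pi'$ be a principal series, a supersingular representation, or a character $\eta\circ\det$. Let $\pi''=\pi'$ in the first two cases, and let $\pi''$ be the twist of the Steinberg representation by $\eta\circ\det$ in the third. Then, functorially in $\pi$,
$$\langle\pi',\pi\rangle_G\cong\RHom_G(\pi'',\pi)_{\OO_C}[1].$$
\end{lem}
\begin{proof}
If $\sigma$ is a finite dimensional representation of a compact open subgroup of $\Gbar$, then $\langle\cInd\sigma,\pi\rangle_G=\RHom_G(\cInd\sigma^\vee,\pi)_{\OO_C}$. Under this identification a map between compact inductions acts by its transpose.

In the first two cases $\pi'$ is the cokernel of an injective Hecke operator $T-\lambda$ on $\cInd\sigma$ for a Serre weight $\sigma$, \cite{BL}. Up to a twist, $T$ is the function $g\mapsto\Sym^a(g\bmod p)$ on the integral matrices with determinant in $p\Zp^\times$. The main involution is adjunction for the invariant form on $\Sym^a$, so $T$ is its own transpose.

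In the third case we resolve $\pi'$ by the chain complex of the tree. Its transpose is the complex of compactly supported cochains, which resolves $\pi''$.
\end{proof}

\begin{cor}\label{invisible}
Let $\pi$ be locally admissible, and suppose that $\RHom_G(\pi'',\pi)=0$ for both constituents $\pi''$ of $\Ind_B^G(\eta\otimes\eta)$. Then $\langle\eta\circ\Nrd,\Sc(\pi)\rangle=0$, and all Ext-groups between $\eta\circ\Nrd$ and $\Sc(\pi)$ vanish, in both directions.
\end{cor}
\begin{proof}
By excision $\cT\mathbf 1=R\Gamma_c(\Omega)$ is the fibre of $R\Gamma(\PP^1)\to(\Ind_B^G\mathbf 1)_{\OO_C}$. Now apply \eqref{adj}, Lemma \ref{sharp} and \eqref{PD}.
\end{proof}

Let $\BB$ be the Banach--Colmez space of sections of $\OO_X(\infty)$ over $C$. It is the universal cover of the formal multiplicative group, and evaluation at $\infty$ gives an exact sequence $0\to\Qp\to\BB\to\mathbb A^1\to0$. Let $\epsilon\in\OO_{C^\flat}$ be a generator of $\Zp(1)$ and let
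$$\psi:\Qp\to(\OO_{C^\flat}/p^\flat)^\times=(\OO_C/p)^\times,\qquad x\mapsto\epsilon^x .$$
This is a smooth character. The next lemma is a Fourier transform in the spirit of Ansch\"utz and Le Bras \cite{AL}.

\begin{lem}\label{ball}
Let $V'$ be a $\Qp$-vector space of dimension $m$. There is a $\GL(V')$-equivariant isomorphism
$$R\Gamma_c(V'\otimes\BB)\cong C_c^\infty(V'^*,k)_{\OO_C}\otimes\omega\circ\det\,[-m].$$
For a suitable $\epsilon$, translation by $v\in V'$ acts as multiplication by $a\mapsto\psi(a(v))$.
\end{lem}
\begin{proof}
The tilt of $V'\otimes\BB$ is the perfectoid open ball with coordinates $X_1,\dots,X_m$. Let $A$ be the $(p^\flat,X_1,\dots,X_m)$-adic completion of $\OO_{C^\flat}[X_i^{1/p^\infty}]$. Both $\GL(V')$ and the translations act on $A$. If we give $A$ the $p^\flat$-adic topology, then the ball is the complement in $\Spa(A[1/p^\flat],A)$ of the closure of the union of the rational subsets $|X_i|=1$. As an almost sheaf, $\OO^+/p^\flat$ is overconvergent and is acyclic on affinoid perfectoids. So the \v{C}ech complex of these subsets identifies $R\Gamma_c$ equivariantly with the local cohomology of $k\otimes A/p^\flat$ along $(X_1,\dots,X_m)$. This is concentrated in degree $m$.

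An element $a\in V'^*$ defines the unit $[a]=\prod(1+X_i)^{a_i}$ of $A$. To a local cohomology class $h$ we attach the function
$$a\mapsto\mathrm{res}\bigl([-a]\,h\,d\log(1+X_1)\cdots d\log(1+X_m)\bigr).$$
On classes defined over $k[[X_1,\dots,X_m]]$ this is the usual isomorphism with the smooth functions on $\Zp^m$. The residue is unchanged under $X_i\mapsto X_i^p$ in the coefficient $[-a]h$. Thus it extends to the perfection, and in the direct limit we obtain $C_c^\infty(V'^*,k)$. The form $\prod d\log(1+X_i)$ is invariant under translations and transforms by a determinant under $\GL_m(\Zp)$. Since $\GL_m(\Zp)$ and $\mathrm{diag}(p,1,\dots,1)$ generate $\GL(V')$, the actions are as stated.
\end{proof}

We view $\psi$ as a character of $N$ and define $\Wh(\pi):=R\Gamma_c(N,\pi\otimes\psi)$.

\begin{lem}\label{whittaker}
If $\pi$ is locally admissible then $\Wh(\pi)$ is concentrated in degree $0$, so that $\Wh$ is exact. If $\pi$ is irreducible, then for every $c>0$ there is a map $(k^{r(\pi)})_{\OO_C}\to\Wh(\pi)$ with kernel and cokernel killed by $p^c$.
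\end{lem}
\begin{proof}
We may assume that $\pi$ is irreducible. We have $\Wh(C_c^\infty(N,k))=k_{\OO_C}$. If $p^{-m}\Zp\subset N$ acts trivially on a representation $Y$ of $N$, then the cohomology of $\Wh(Y)$ is killed by $\psi(p^{-m})-1$, and the valuation of this element tends to $0$. So it is enough to find, for every $m$, an $N$-equivariant map $C_c^\infty(N,k)^{r(\pi)}\to\pi$ such that $p^{-m}\Zp$ acts trivially on its kernel and cokernel. If $\pi$ is not supersingular this follows from the Bruhat decomposition.

Let $\pi$ be supersingular, and let $\widetilde E=k((x^{1/p^\infty}))$, with ring of integers $\widetilde E^+$. By \cite[\S III]{CD} we have $\pi\cong\widetilde{\mathbf D}/\widetilde{\mathbf D}^+$. Here $\widetilde{\mathbf D}$ is a two dimensional $\widetilde E$-vector space, $\widetilde{\mathbf D}^+$ is an open bounded $\widetilde E^+$-submodule, and $b\in N$ acts by $(1+x)^b$. An almost orthogonal basis gives a free submodule of $\widetilde{\mathbf D}^+$ with quotient killed by $x^{1/p^m}$. As $\widetilde E/\widetilde E^+\cong C_c^\infty(N,k)$, this yields the map.
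\end{proof}

\begin{prop}\label{GG}
Let $\pi_0$ be a principal series and let $\pi$ be locally admissible. Then $\langle\Sc(\pi_0),\Sc(\pi)\rangle_{\OO_C}$ has a finite filtration, functorial in $\pi$, with the following graded pieces: one copy of $\Wh(\pi)[-2]$, and shifts of $\RHom_G(\pi'',\pi)_{\OO_C}$ for representations $\pi''$ of finite length in the block of $\pi_0$.
\end{prop}
\begin{proof}
After twisting we may assume that $\pi_0=\Ind_B^G(\delta\otimes1)$. A point $\ell\in\PP^1$ defines a bundle $V\otimes\OO_X\subset\cE_\ell\subset V\otimes\OO_X(\infty)$. Let
$$\overline Y=\{(\ell,s):\ \ell\in\PP^1,\ s\in(V\otimes\BB)\setminus0,\ s(\infty)\in\ell\}$$
be the space of non-zero sections of these bundles, and let $Y$ be its open part over $\Omega$. By \eqref{W} and base change, $\cT\Sc(\pi_0)$ is the $\delta$-eigenspace of $R\Gamma_c(Y/Z_0)$. We first filter $R\Gamma_c(Y)$ as a complex of $G$-representations. We omit the subscript $\OO_C$.

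The map $\overline Y\to(V\otimes\BB)\setminus0$ is proper. It has fibre $\PP^1$ over $V\setminus0$, and is an isomorphism elsewhere. So by excision and Lemma \ref{ball}, $R\Gamma_c(\overline Y)$ is filtered by shifts of
\begin{equation}\label{pieces}
\mathbf 1,\qquad\omega\circ\det,\qquad C_c^\infty(V\setminus0),\qquad C_c^\infty(V^*\setminus0)\otimes\omega\circ\det .
\end{equation}

The complement of $Y$ is $G\times^B((\BB\times\Qp)\setminus0)$, where $b\in N$ acts by $(s_1,s_2)\mapsto(s_1+bs_2,s_2)$. By Lemma \ref{ball},
$$R\Gamma_c(\BB\times\Qp)=C_c^\infty(\Qp\times\Qp)\otimes(\omega\otimes1)[-1],$$
and $b$ acts on functions of $(a,s_2)$ as multiplication by $\psi(abs_2)$. We filter this by the four orbits of the diagonal torus. After induction to $G$, the two punctured axes give the last two representations in \eqref{pieces}, the origin gives $\Ind_B^G(\omega\otimes1)$, and the open orbit gives $\cInd_N^G\psi$. Removing the point $0$ from $\BB\times\Qp$ adds a shift of $\Ind_B^G\mathbf 1$. The complement contributes to $R\Gamma_c(Y)$ with a further shift by $-1$. So $\cInd_N^G\psi$ occurs exactly once, and in degree $2$.

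Now we push forward along $G\to\Gbar$ and take the $\delta$-eigenspace. The last two representations in \eqref{pieces} give $\pi_0$ and $\Ind_B^G(\omega\otimes\delta\omega^{-1})=\check\pi_0$. The representations $\mathbf 1$, $\Ind_B^G\mathbf 1$, $\Ind_B^G(\omega\otimes1)$ and $\omega\circ\det$ contribute only if $\delta$ is $1$, $1$, $\omega$ and $\omega^2$ respectively. In that case they contribute finitely many shifts of themselves, and they lie in the block of $\pi_0$. Finally, the pairing of $\cInd_N^{\Gbar}\psi$ with $\pi$ is $\Wh(\pi)$. We conclude by \eqref{adj} and Lemma \ref{sharp}.
\end{proof}

\begin{cor}\label{transversal}
Let $\pi_0$ be a principal series, and let $\pi$ be a $k$-representation of finite length with no constituent in the block of $\pi_0$. Then each of the complexes
$$\langle\Sc(\pi_0),\Sc(\pi)\rangle,\qquad\RHom(\Sc(\pi),\Sc(\pi_0)),\qquad\RHom(\Sc(\pi_0),\Sc(\pi))$$
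is concentrated in degree $2$, where its cohomology has dimension $r(\pi)$.
\end{cor}
\begin{proof}
For the first complex we may take $\pi$ irreducible. The assertion then follows from Proposition \ref{GG} and Lemma \ref{whittaker} by comparing normalized lengths. If $\pi'$ is a principal series or supersingular, then \eqref{PD} and \eqref{HM} give
$$\Ext^i(\tau,\Sc(\pi'))\cong H^{4-i}\langle\tau,\Sc(\check\pi')\rangle^\vee .$$
This settles the second complex, and the third when $\pi$ is a principal series or supersingular. If $\pi$ is a character then the third complex vanishes by Corollary \ref{invisible}. The general case follows by d\'evissage.
\end{proof}

\subsection{Self-extensions of supersingular representations}
The next proof imitates a standard fact from the geometric Langlands program: the identity is a direct summand of the composite of a Hecke functor with its adjoint.

\begin{prop}\label{nonsplit}
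Let $\pi$ be supersingular and let $\pi\subset\pi'$ be a non-split extension of $\pi$ by itself over $k$. Then $\Sc(\pi)\to\Sc(\pi')$ has no $D^\times$-equivariant left inverse.
\end{prop}
\begin{proof}
Let $\pi_1$ be $\pi$ or $\pi'$. Let $Y$ be the space of pairs $(\ell,\cE_0')$, where $\ell\in\PP^1$ and $\cE_0'\subset\cE_\ell$ is a pointwise trivial modification of degree one at $\infty$. It is open in a $\PP^1$-bundle over $\PP^1$. The bundle $\cE'_0$ defines a $G$-torsor on $Y$, and hence a sheaf attached to $\pi_1$. Let $\Phi(\pi_1)$ be its compactly supported cohomology.

The part of $Y$ over $\Omega$ contributes $\cT\Sc(\pi_1)$. The fibre over a rational point is $\BB/\Qp$, and there the torsor reduces to the $N$-torsor $\BB$. So there is a triangle
$$\cT\Sc(\pi_1)\to\Phi(\pi_1)\to\Ind_B^G\sigma,\qquad\sigma=R\Gamma_c(N,R\Gamma_c(\BB)\otimes\pi_1).$$
The description of $\pi$ in Lemma \ref{whittaker} shows that $\pi_1$ is injective for every compact open subgroup of $N$. The functor $R\Gamma_c(N,-)$ is the direct limit of the cohomology of these subgroups under corestriction. Hence $\sigma$ and $R\Gamma_c(N,\sigma\otimes\pi)$ are concentrated in degree $1$. The torus of $\Gbar$ has dimension one, so $\langle\Ind_B^G\sigma,\pi\rangle_G$ lies in degrees at most $2$. By \eqref{adj} we obtain
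$$H^4\langle\Sc(\pi_1),\Sc(\pi)\rangle_{\OO_C}\cong H^4\langle\Phi(\pi_1),\pi\rangle_G .$$

The locus $\cE_0'=V\otimes\OO_X$ is a $G$-stable section $\Delta\cong\PP^1$ of $Y$. Our sheaf is constant on $\Delta$, and the normal bundle $\mathcal Hom(V/\ell,\ell)$ has degree $-2$. Kummer theory gives an equivariant cycle class in $H^2_\Delta(Y,\mu_p)$, and so there are maps
$$\pi_1[-2]\to R\Gamma(\Delta,\pi_1)[-2]\to\Phi(\pi_1)\to R\Gamma(\Delta,\pi_1)\to\pi_1[-2].$$
Their composite is $-2$, which is a unit. By Lemma \ref{sharp}, $\Ext^3_G(\pi,\pi_1)_{\OO_C}$ is therefore a direct summand of $H^4\langle\Sc(\pi_1),\Sc(\pi)\rangle_{\OO_C}$, functorially in $\pi_1$.

A left inverse would thus make $\Ext^3_G(\pi,\pi)\to\Ext^3_G(\pi,\pi')$ injective. By (P2) this is the map $\Ext^3_R(k,k)\to\Ext^3_R(k,k[x]/x^2)$. Since $\Ext^3_R(k,-)\cong k\otimes_R-$, the map is zero and its source is not.
\end{proof}

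\section{Flatness and rigidity}\label{flat}

\begin{lem}\label{bounded}
Let $M$ be a finitely generated $\Lbar$-module. If some $\theta$ occurs with bounded multiplicity in the finite quotients of $M$, then $M$ is finite.
\end{lem}
\begin{proof}
Consider the pro-$p$ radical of $\OO_D^\times$ modulo its centre. By \cite[\S2]{HW2} the graded ring of its Iwasawa algebra is generated by elements $y$ and $z$ such that $h=[y,z]$ is central, and $\F_{p^2}^\times$ acts on $y$ and $z$ by mutually inverse characters of order $p+1$. The central character allows $p+1$ characters of $\F_{p^2}^\times$, and $y$ and $z$ permute these cyclically. By assumption two of them do not occur in $\mathrm{gr}^{\ge n}M$ for large $n$. So the annihilator of $\mathrm{gr}^{\ge n}M$ contains $y^{p-1}$ and $z^{p-1}$. It then also contains $\mathrm{ad}(z)^{p-1}(y^{p-1})=(p-1)!\,h^{p-1}$, and so has finite codimension.
\end{proof}

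\begin{lem}\label{injective}
Let $\pi$ be non-special and $I=I_\pi$. Then $\Sc^0(I)=\Sc^2(I)=0$, and $\Sc^1(I)$ is injective and contains no character. For every $\theta$ the module $\Hom(\theta,\Sc^1(I))^\vee$ is free of finite rank over $k[[f]]$.
\end{lem}
\begin{proof}
The socle of $I$ is not a character, so $\Sc^0(I)=0$. Corollary \ref{invisible} applies to $I$ and every $\eta$. By (P3) we have $\DD(I[f^n])=\pi'[-3]$ for a representation $\pi'$. So \eqref{PD} and \eqref{HM} give
$$H^i\langle\theta,\Sc(I[f^n])\rangle^\vee\cong\Ext^{2-i}(\theta,\Sc(\pi')).$$
This vanishes for $i\ge2$, since $D^1$ acts trivially on $\Sc^0(\pi')$. In the limit we find that $\Ext^i(F,\Sc(I))=0$ for $i\ge2$ and all finite $F$. Hence $\Sc^2(I)=0$ and $\Sc^1(I)$ is injective.

The same vanishing for $n=1$ shows that $f$ is surjective on $\Hom(\theta,\Sc^1(I))$. Its kernel is finite, because $I[f]$ is admissible.
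\end{proof}

Let $\pi_0$ be generic, with injective envelope $\widetilde I$. By (P2) and \cite[Prop.\,3.7]{cons} the module $\Sd(\widetilde I)$ is $\cZ$-flat, and its fibre is an extension of $\Sd(\pi_0)$ and $\Sd(\check\pi_0)$. By Proposition \ref{units}(i) some element of $G_{\Qp}$ of order prime to $p$, in the profinite sense, acts on these two pieces by different scalars. Its eigenspaces give a decomposition
\begin{equation}\label{eigen}
\Sd(\widetilde I)=P\oplus P'
\end{equation}
into $\cZ$-flat modules with fibres $\Sd(\pi_0)$ and $\Sd(\check\pi_0)$. For a finitely generated $\Lbar$-module $M$ we define the compact $R$-module
$$\fA(M)=\fA_{\pi_0}(M):=P\otimes_\Lambda M .$$

\begin{lem}\label{test}
The functor $\fA$ is exact, and $M$ is finite if and only if $\fA(M)$ is finitely generated over $k[[f]]$. If $\pi$ is as in Corollary \ref{transversal}, then $\fA(\Sd(\pi))$ is a free $R$-module of rank $r(\pi)$ and $\fA(\Sc^2(\pi)^\vee)=0$.
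\end{lem}
\begin{proof}
By Lemma \ref{injective} the $\Lbar$-module $P/\varpi$ is projective, and $\fA(F)$ is finite free over $k[[f]]$ for finite $F$. By Corollary \ref{transversal} we have $\Sc^1(\pi_0)\ne0$. So it contains some $\theta$, and $\fA(\theta)\ne0$. If $\fA(M)$ is finitely generated over $k[[f]]$, then its rank bounds the multiplicity of $\theta$ in the finite quotients of $M$, and Lemma \ref{bounded} applies.

By flatness, $k\otimes_R^{\mathbb L}\fA(\Sc(\pi)^\vee)$ is dual to $\langle\Sc^1(\pi_0),\Sc(\pi)\rangle$. This is concentrated in degree $1$ and has dimension $r(\pi)$. The last assertion now follows from the topological Nakayama lemma, applied to a minimal complex of topologically free modules representing $\fA(\Sc(\pi)^\vee)$.
\end{proof}

Let $\pi$ be supersingular. The lemma shows that $\Sc^2(\pi)$ is finite. Its dual is then $H^{-2}(\DD\Sc(\pi))$, which vanishes by \eqref{HM}. So $\Sc^2(\pi)=0$, as was shown in the generic case in \cite{HW1}. It follows that for every $\pi$ of finite length, $\Sc^0(\pi)$ and $\Sc^2(\pi)$ are finite and have only characters as constituents. If $\pi$ is non-special then \eqref{HM} reads $\DD^i\Sc^1(\pi)=\Sc^i(\check\pi)$. So $\Sd(\pi)$ has dimension at most one, and \eqref{loc} becomes
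\begin{equation}\label{four}
0\to\Sc^0(\check\pi)\to\Sd(\pi)\to\Sd(\pi)^\loc\to\Sc^1(\check\pi)\to0 .
\end{equation}
If $\pi$ is generic or supersingular, then the first term is zero and $\Sd(\pi)\check{\ }\cong\Sd(\check\pi)$.

\begin{prop}\label{rigid}
For generic $\pi_0$ the module $\Sd(\pi_0)^\loc$ is independent of $\pi_0$, and it is isomorphic to $\Mbar:=(\cA[\varpi]^\vee)^\loc$. In the quotient category $\Sd(\pi_0)$ is simple, with endomorphism ring $k$. If $\pi$ is any $k$-representation of finite length, then $\Sd(\pi)$ has dimension at most one and
$$\Sd(\pi)^\loc\cong\Mbar^{\oplus r(\pi)},\qquad\Ext^1_{\Lbar}(\Sd(\pi),\Mbar)=0 .$$
\end{prop}
\begin{proof}
Let $\pi_0$ be generic, and let $\pi$ have no constituent in its block. By Corollary \ref{invisible}, we may replace $\Sc(\pi)$ by $\Sc^1(\pi)[-1]$ in Corollary \ref{transversal}. So $\Ext^i(\Sd(\pi),\Sd(\pi_0))=0$ for $i=0,1$. Moreover,
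$$\Ext^i(\Sd(\pi),\Sc^1(\check\pi_0))=H^i\langle\Sc^1(\pi),\Sc^1(\check\pi_0)\rangle$$
vanishes for $i\neq0$ and has dimension $r(\pi)$ for $i=0$. From \eqref{four} we obtain
\begin{equation}\label{hom}
\dim\Hom(\Sd(\pi),\Sd(\pi_0)^\loc)=r(\pi),\qquad\Ext^1(\Sd(\pi),\Sd(\pi_0)^\loc)=0 .
\end{equation}
By the \textit{rank} of $M$ we will mean the $R$-rank of $\fA(M)$, where $\fA$ is formed with an auxiliary generic representation in a block different from all those under discussion. The rank is additive and vanishes on finite modules. By Lemma \ref{test} an infinite submodule of $\Sd(\pi)$ has positive rank, since $\fA$ turns it into a non-zero submodule of a free module.

Let $\pi_1$ be generic and not in the block of $\pi_0$. By \eqref{hom} there is a non-zero map $\Sd(\pi_1)\to\Sd(\pi_0)^\loc$. Its image has positive rank. So its kernel has rank zero, and is finite. By symmetry, and since the lengths in the quotient category are finite, we get $\Sd(\pi_1)^\loc\cong\Sd(\pi_0)^\loc$. This proves independence. By \eqref{hom} the endomorphism ring is $k$.

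To prove simplicity let $M=\Sd(\pi_1)$ and $\fA=\fA_{\pi_0}$. We have
$$\Hom(M^\loc/M,\Sc^1(\pi_0))=\Hom(\Sc^1(\check\pi_1),\Sc^1(\pi_0))=0,$$
and $\Hom(M,\Sc^1(\pi_0))$ is one dimensional. So every non-zero map $M^\loc\to\Sc^1(\pi_0)$ is a multiple of the projection $M^\loc\cong\Sd(\check\pi_0)^\loc\to\Sc^1(\pi_0)$. In particular its kernel is finitely generated.

Fix an isomorphism $\phi:\fA(M)\cong R$. If $M'/M$ is finite, then $\fA(M'/M)$ has codimension at least $2$ over the regular ring $R$. So $\phi$ extends uniquely to $\fA(M')\to R$. The dual of $k\otimes_R\fA(M')$ is $\Hom(M',\Sc^1(\pi_0))$. Hence, by reducing $\phi$ modulo the maximal ideal and letting $M'$ exhaust $M^\loc$, we obtain a non-zero map $u:M^\loc\to\Sc^1(\pi_0)$.

Now let $Q\subset M$ be a non-zero submodule. The module $Q^\loc/Q=\check Q^\vee$ is an infinite union of finite modules, so $Q^\loc$ is not finitely generated. Therefore $u$ does not vanish on it. This means that $\phi(\fA(Q'))=R$ for some finitely generated $Q\subset Q'\subset Q^\loc$. Then $\fA(M/Q)=R/\phi(\fA(Q))$ is a quotient of $\fA(Q'/Q)$, and $M/Q$ is finite by Lemma \ref{test}. So $M$ is simple in the quotient category.

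For general $\pi$ we choose $\pi_0$ such that \eqref{hom} holds. It gives a map $\Sd(\pi)\to(\Sd(\pi_0)^\loc)^{r(\pi)}$, which by simplicity is an epimorphism in the quotient category. Its kernel has rank zero and so is finite. We apply this to $\pi=\Ind_B^G(\zeta\otimes1)$ and use Proposition \ref{units}(ii) to identify $\Sd(\pi_0)^\loc$ with $\Mbar$.
\end{proof}

The functor $\pi\mapsto\Sd(\pi)^\loc$ is exact on $\OO$-torsion representations of finite length. So by Proposition \ref{units}(ii) the module $\cA[\varpi^n]^\vee=\cA^\vee/\varpi^n$ has length $n$ in the quotient category. It follows that
$$\cM=\varprojlim_n\,(\cA^\vee/\varpi^n)^\loc$$
is $\OO$-torsion free, with $\cM/\varpi^n=(\cA^\vee/\varpi^n)^\loc$. We let $\cM_\infty=\cM\otimes_\OO L/\OO$ and
$$\WW(\pi):=\Hom_\Lambda(\Sd(\pi),\cM_\infty).$$
This carries an action of $G_{\Qp}$. We extend $\WW$ to locally admissible representations by direct limits.

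\begin{thm}\label{structure}
The functor $\WW$ is exact. If $\pi$ has finite length, then $\WW(\pi)$ has length $r(\pi)$ over $\OO$, and evaluation induces an isomorphism
$$\Sd(\pi)^\loc\cong\Hom_\OO(\WW(\pi),\cM_\infty)\cong\WW(\pi)^\vee\otimes_\OO\cM .$$
\end{thm}
\begin{proof}
The module $\cM_\infty$ is divisible, with $\varpi$-torsion $\Mbar$. So $\Ext^i_\Lambda(M,\cM_\infty)=\Ext^i_{\Lbar}(M,\Mbar)$ for every $\Lbar$-module $M$. These groups vanish if $M$ is finite. By Proposition \ref{rigid} and d\'evissage, $\Ext^1_\Lambda(\Sd(\pi),\cM_\infty)=0$ for all $\pi$ of finite length. Hence $\WW$ is exact. Both sides of the isomorphism are now exact in $\pi$, and for $\pi$ killed by $\varpi$ the assertion follows from Proposition \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}]
The first assertion is contained in Proposition \ref{rigid}. By exactness $\WW(\Theta/\varpi^n)$ is free of rank $r$ over $\OO/\varpi^n$. So $\Sd(\Theta/\varpi^n)^\loc\cong(\cM/\varpi^n)^r$.
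\end{proof}

\section{Lattices modulo $p$}\label{lattices}

By Proposition \ref{rigid} the intersection of two lattices in $\Mbar$ has finite index in both, and a non-zero map between lattices is a scalar multiple of an inclusion. So a lattice is determined by its isomorphism class. If $M$ is a lattice then $\check M$ is isomorphic to a lattice, because $\Sd(\pi)\check{\ }\cong\Sd(\check\pi)$ for generic $\pi$.

Let $\sigma_{a,b}=\Sym^ak^2\otimes\det^b$, with $\sigma_{-1,b}=0$. Let $\Theta(\theta)$ be the cuspidal representation of $\GL_2(\F_p)$ attached to the Teichm\"uller lifts of the characters in $\theta$. For $1\le i\le p$ the constituents of the reduction of $\Theta(\theta_i)$ are $\sigma_{i-2,1}$ and $\sigma_{p-1-i,i}$, \cite[Lem.\,3.1.1]{CDT}. The $K$-socle of a supersingular representation has the form $\sigma_{a,b}\oplus\sigma_{p-1-a,a+b}$, and each Serre weight with the right central character occurs for exactly one of them.

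Under genericity assumptions the following lemma can be found in \cite{HW1}.

\begin{lem}\label{global}
\begin{itemize}
\item[(i)] If $\pi$ is generic, then $\Sc^1(\pi)\cong\Sc^1(\check\pi)$ as representations of $D^\times$.
\item[(ii)] If $\pi$ is supersingular, then $G_{\Qp}$ acts absolutely irreducibly on $\WW(\pi)$. Moreover, $\theta$ embeds in $\Sc^1(\pi)$ if and only if a constituent of the reduction of $\Theta(\theta)$ embeds in $\pi|_K$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\bar r$ be the semisimple Galois representation of the block. By \cite[App.\,A]{GK} an unramified twist of $\bar r$ is the restriction of an absolutely irreducible modular representation $\bar\rho$ of a totally real field. The lemma is invariant under twists. We may thus place ourselves in the setting of \cite[\S\S5, 6]{cons}, with a central character of order prime to $p$, trivial weight and small level away from the chosen place. Let $\mathfrak n$ be the maximal ideal attached to $\bar\rho$, and let $\Sigma\ne0$ be the localization at $\mathfrak n$ of the space of $L/\OO$-valued forms on the definite quaternion algebra.

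By \cite[Lem.\,5.1, 5.3, Prop.\,5.4]{cons}, $\Sigma$ is admissible and $K$-injective and lies in the block of $\pi$. By \cite[Lem.\,6.2, Prop.\,6.4]{cons}, $\Sc^1(\Sigma)$ is the localized completed cohomology of a tower of Shimura curves, and it is $\OO_D^\times$-injective. The functor $\Sc^1$ is exact on the block, so $\Sc^1(\Sigma[\mathfrak n])=\Sc^1(\Sigma)[\mathfrak n]$. By \cite[\S5]{scholze} this has the form $\bar r'\otimes\tau$, where $\bar r'$ is a twist of $\bar r$ and $\tau$ is a representation of $D^\times$. The representation $\Sigma[\mathfrak n]$ has finite length, by \cite[Cor.\,5.6, Lem.\,5.8]{cons}.

In case (i) we take the two eigenspaces of the Galois element used in \eqref{eigen}. Both are isomorphic to $\tau$. One is a successive extension of copies of $\Sc^1(\pi)$, and the other of copies of $\Sc^1(\check\pi)$. So there are non-zero maps in both directions between the lattices $\Sd(\pi)$ and $\Sd(\check\pi)$, and they coincide.

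In case (ii), $\WW(\pi)$ is two dimensional and $\bar r'$-isotypic, so it is $\bar r'$. Next, $\theta$ embeds in $\Sc^1(\pi)$ if and only if it embeds in $\Sc^1(\Sigma)$. By injectivity this happens if and only if its lift occurs in a classical form of weight two on the Shimura curve, localized at $\mathfrak n$. By the classical Jacquet--Langlands correspondence this is equivalent to $\Theta(\theta)$ occurring in such a form on the definite algebra. Since $\Sigma$ is $K$-injective, this means that a constituent of the reduction of $\Theta(\theta)$ embeds in $\Sigma$, or equivalently in $\pi$.
\end{proof}

Let $\pi$ be non-special. The image of $\Sd(\pi)$ in $\WW(\pi)^\vee\otimes\Mbar$ is stable under $G_{\Qp}$, and hence under $\End_k(\WW(\pi))$. So it is equal to
$$\WW(\pi)^\vee\otimes M_\pi$$
for a lattice $M_\pi$. By Lemma \ref{global}(i) this lattice depends only on the block of $\pi$. The map of Theorem \ref{thm_C} is $\pi\mapsto M_\pi$.

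Since $\Sc^1(\pi)$ embeds in $\Sc^1(I_\pi)$ if there is no character in the block, Lemma \ref{injective} then shows that $M_\pi$ has no one dimensional quotient. The same holds in the remaining case. Indeed, there $\pi$ is a twist of $\Ind_B^G(\omega^2\otimes1)$, and we may read off the socle from \eqref{adj}: for a character $\eta$, the complex $\cT\eta$ has cohomology $\mathrm{St}\otimes\eta$ in degree $1$ and $\eta$ in degree $2$, where $\mathrm{St}$ is the Steinberg representation. The resolution of $\mathrm{St}$ in Lemma \ref{sharp} has the chain complex of the tree as its transpose. So $H^1\langle\eta,\Sc(\pi)\rangle$ is built from $\Ext^1_G(\eta\circ\det,\pi)$ and $\Hom_G(\mathrm{St}\otimes\eta,\pi)=0$. The first group need not vanish for the character in the block. To treat all cases alike we therefore \textit{replace $M_\pi$ by $M_\pi^-$ from now on}, where for a lattice $M$ we let $M^-$ be the smallest submodule such that $M/M^-$ has only characters as constituents. It exists, and has finite index, by Lemma \ref{bounded}. With this definition no $M_\pi$ has a one dimensional quotient, and nothing has changed in the blocks without characters.

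\begin{lem}\label{distinct}
If $\pi$ and $\pi'$ are non-special and lie in different blocks, and one of them is a principal series, then $M_\pi\ne M_{\pi'}$.
\end{lem}
\begin{proof}
By \eqref{four} and the calculation above, $\Sd(\pi)$ and $M_\pi^{r(\pi)}$ differ only by finitely many characters $\eta\circ\Nrd$ with $\eta\circ\det$ in the block of $\pi$, and the same holds for $\pi'$. Here we use Corollary \ref{invisible}, and the fact that there are no Ext-groups between distinct characters, as $D^\times/\Qp^\times$ has cohomology with values in a non-trivial character equal to zero. For the same reasons these characters do not contribute to $\RHom(\Sd(\pi),\Sd(\pi'))$. So $\Hom(M_\pi,M_{\pi'})=0$ by Corollary \ref{transversal}.
\end{proof}

After a twist, any given $\theta$ is equal to $\theta_i$ with $1\le i\le(p+1)/2\le p-2$. Let $\mu_\lambda$ be the unramified character with $\mu_\lambda(p)=\lambda$. By Proposition \ref{units}(iii), $\theta$ embeds in $\Sc^1(\pi_\lambda)$ for all the irreducible representations
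\begin{equation}\label{family}
\pi_\lambda=\Ind_B^G(\omega^i\mu_\lambda\otimes\mu_\lambda^{-1}),\qquad\lambda\in\overline k^\times .
\end{equation}
They lie in different blocks, except that $\check\pi_\lambda=\pi_{1/\lambda}$ when $i=1$. For $\pi_\lambda$ and $\pi_{\lambda'}$ in different blocks we have $\dim H^0\langle\Sc^1(\pi_\lambda),\Sc^1(\pi_{\lambda'})\rangle=1$. So $\theta$ occurs once in the socle of each $\Sc^1(\pi_\lambda)$, and any other irreducible representation occurs for at most one block. Hence all but finitely many $\pi_\lambda$ are generic and such that $\Sc^1(\pi_\lambda)$ has socle $\theta$. We call them \textit{test representations} for $\theta$.

Let $I=I_\pi$ with $\pi$ non-special. For any $\Lbar$-module $Y$ we put
$$\HH^i_I(Y):=\varinjlim_{\pi'}\Ext^i_{\Lbar}(\Sd(\pi'),Y),$$
where $\pi'$ runs over the subrepresentations of $I$ of finite length. We have $\HH^0_I(\Mbar)=\WW(I)$ and $\HH^1_I(\Mbar)=0$. If $Y$ is smooth then $\HH^i_I(Y)=H^i\langle Y,\Sc^1(I)\rangle$. By Lemma \ref{injective} this vanishes for $i>0$, is $f$-divisible for $i=0$, and vanishes altogether if $Y$ is a character. So for a lattice $M$ we have $\HH^i_I(M)=\HH^i_I(M^-)$, there is an exact sequence
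\begin{equation}\label{H01}
0\to\HH^0_I(M)\to\WW(I)\to\HH^0_I(\Mbar/M)\to\HH^1_I(M)\to0,
\end{equation}
and $\HH^1_I(M)$ is $f$-divisible. We write $\cork$ for the $k[[f]]$-rank of the Pontryagin dual, and we let $e_I(\theta)=\cork\HH^0_I(\theta)$. If $\pi$ is a test representation for $\theta$, then $e_I(\theta)>0$, and by Lemma \ref{global}(i) we have $e_I(\theta')=0$ for $\theta'\ne\theta$.

\begin{lem}\label{index}
The lattices $M_\pi$ are balanced. For every lattice $M$, the duals of $\HH^0_I(M)$ and $\HH^1_I(M)$ are finitely generated over $k[[f]]$, and
$$\cork\HH^0_I(M)-\cork\HH^1_I(M)=\sum_\theta\ind_\theta(M)\,e_I(\theta).$$
Moreover, $\ind_\theta(\check M)=-\ind_\theta(M)$.
\end{lem}
\begin{proof}
Let $\pi_0$ be generic and outside the block of $I$. As at the start of the proof of Proposition \ref{rigid}, both $\HH^0_I$ and $\HH^1_I$ vanish on $M_{\pi_0}$. For lattices $M\subset M'$ we have an exact sequence
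$$0\to\HH^0_I(M)\to\HH^0_I(M')\to\HH^0_I(M'/M)\to\HH^1_I(M)\to\HH^1_I(M')\to0 .$$
This proves the finiteness, and the formula with $\ind_\theta(M)-\ind_\theta(M_{\pi_0})$ in place of $\ind_\theta(M)$.

Now let $\pi$ be non-special or equal to $\Ind_B^G(\zeta\otimes1)$, and let $I$ belong to a test representation for $\theta$ outside the block of $\pi$. By Corollaries \ref{invisible} and \ref{transversal}, $\HH^0_I$ and $\HH^1_I$ vanish on $\Sd(\pi)$. They then vanish on its quotient by any finite submodule. So they vanish on $M_\pi$, and in the second case on $M_0$, by Proposition \ref{units}(ii). The formula just proved shows that all these lattices have the same $\theta$-index, which must be $\ind_\theta(M_0)=0$. The last assertion follows from \eqref{dual_incl}, since $\check M_{\pi_0}=M_{\pi_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_C}]
Every balanced lattice has a quotient $\theta$. We fix $\theta$, and two test representations $\pi$, $\pi'$ for $\theta$ in different blocks. Let $k$ be any sufficiently large finite field, and let $Q=M_\pi\cap M_{\pi'}$. We claim that at most $|k|+1$ balanced lattices defined over $k$ have $\theta$ as a quotient.

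Let $M$ be one of them, and let $M'$ be the kernel of a surjection $M\to\theta$. By Lemma \ref{index} we have $\HH^0_{I_\pi}(\check M')\ne0$. By d\'evissage there is a non-zero map $M_\pi\to\check M'$, and dually $M'\subset M_\pi$. The same holds for $\pi'$, so $M'\subset Q$. Since the indices of $M$ and $M_\pi$ agree, $M_\pi/M'$ has exactly one two dimensional constituent. The module $M_\pi/Q$ is non-zero by Corollary \ref{transversal}, and so it has a two dimensional quotient. Hence all constituents of $Q/M'$ are characters. It follows that $(M+Q)/Q\cong\theta$ and that $M=(M+Q)^-$. So $M$ is determined by a line in $\Hom(\theta,\Mbar/Q)$. By \eqref{four} and Lemma \ref{global}(i), $\Mbar/Q$ embeds in $\Sc^1(\pi)\oplus\Sc^1(\pi')$. So this space has dimension at most $2$, and the claim follows.

We now exhibit $|k|+1$ such lattices. We twist so that $\theta=\theta_i$ is as in \eqref{family}. If $\theta$ embeds in $\Sc^1(\pi_1)$, with $\pi_1$ non-special, then $\theta$ is a quotient of $M_{\pi_1}$, because $\Sd(\pi_1)$ and $M_{\pi_1}^{r(\pi_1)}$ differ only by characters.

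Suppose that $i\ge2$. The $\pi_\lambda$ with $\lambda\in k^\times$ give $|k|-1$ lattices. By Lemma \ref{global}(ii) exactly two supersingular representations $\pi_1$, $\pi_2$ contribute. Their $K$-socles are $\sigma_{i-2,1}\oplus\sigma_{p+1-i,i-1}$ and $\sigma_{p-1-i,i}\oplus\sigma_{i,0}$. Let $\theta'=\theta_{i+2}\otimes\omega^{-1}\circ\Nrd$. The reduction of $\Theta(\theta')$ has constituents $\sigma_{i,0}$ and $\sigma_{p-3-i,i+1}$. By comparing the exponents of $\det$ we see that $\theta'$ is a quotient of $M_{\pi_2}$ and not of $M_{\pi_1}$. Together with Lemma \ref{distinct}, this shows that all $|k|+1$ lattices are distinct.

Suppose that $i=1$. The block of $\pi_\lambda$ depends exactly on $\lambda+\lambda^{-1}$. If this element lies in $k$, then $M_{\pi_\lambda}$ is fixed by the Galois group of $k$, and so is defined over $k$. This gives $|k|$ lattices. The supersingular representation containing $\sigma_{p-2,1}$ gives one more, and they are distinct by Lemma \ref{distinct}.

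So every balanced lattice is of the form $M_\pi$. For injectivity, Lemma \ref{distinct} leaves only the case of two supersingular representations. If they have the same lattice then they contribute to the same $\theta$, and we have just excluded this.
\end{proof}

\begin{prop}\label{unobstructed}
If $\pi$ is non-special and $I=I_\pi$, then $\HH^0_I(M_\pi)\ne0$ and $\HH^1_I(M_\pi)=0$.
\end{prop}
\begin{proof}
Let $M$ be the image of a non-zero element of $\WW(\pi)\subset\WW(I)$, so that $M^-=M_\pi$. This element lies in $\HH^0_I(M)=\HH^0_I(M_\pi)$, which proves the first assertion. Since $\HH^1_I(M)$ is $f$-divisible and $f$-power torsion, it remains to show that it is finite.

Suppose that $\pi$ is a principal series. By \eqref{four} and \eqref{H01}, $\HH^1_I(M)$ is a quotient of
$$Y:=H^0\langle\Sc^1(\check\pi),\Sc^1(I)\rangle=H^2\langle\Sc(\check\pi),\Sc(I)\rangle .$$
By Lemma \ref{index} its dual has dimension at most one, and so it is killed by a non-zero $g\in R$. By (P1) we have $\VV(I/gI)=0$, so Lemma \ref{whittaker} shows that $g$ is surjective on $\Wh(I)$. The complexes $\RHom_G(\pi'',I)$ in Proposition \ref{GG} have finite cohomology. So $Y_{\OO_C}$ and $\Wh(I)$ are isomorphic, compatibly with $g$, modulo the Serre subcategory generated by $\OO_C/p$. Hence $(Y/gY)_{\OO_C}$ has finite normalized length, and $Y/gY$ is finite.

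Suppose that $\pi$ is supersingular, so that $\Sd(\pi)=\WW(\pi)^\vee\otimes M_\pi$. By Lemma \ref{index} it is enough to show that $\HH^0_I(M_\pi)$ is finite. By (P2) and exactness, $\WW(I)^\vee$ is free of rank $2$ over $R$. By Lemma \ref{global}(ii) and Nakayama's lemma, $R[G_{\Qp}]$ surjects onto its endomorphism ring. The submodule $\HH^0_I(M_\pi)$ of $\WW(I)$ is stable under $R[G_{\Qp}]$, and so it equals $\WW(I[\mathfrak a])$ for an ideal $\mathfrak a$ of $R$. If it is infinite, then $I[\mathfrak a]$ contains a non-split extension $\pi'$ of $\pi$ by itself, and $\Sd(\pi')$ maps into $\WW(\pi')^\vee\otimes M_\pi$. By the five lemma this map is an isomorphism. Hence $\Sc^1(\pi)\to\Sc^1(\pi')$ splits, which contradicts Proposition \ref{nonsplit}.
\end{proof}

\section{Main result}\label{main}

For a finitely generated $\OO$-torsion free $\Lambda$-module $\cL$ we put $\check\cL=\Ext^2_\Lambda(\cL,\Lambda)$.

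\begin{lem}\label{embed}
Let $\cL$ be finitely generated and $\OO$-torsion free.
\begin{itemize}
\item[(i)] If $\cL/\varpi$ is isomorphic to a lattice in $\Mbar$, then $\cL$ is isomorphic to a lattice in $\cM$. In this case $\check\cL/\varpi\cong(\cL/\varpi)\check{\ }$, the module $\cL$ is its own bidual, and every proper quotient of $\cL[1/p]$ is finite dimensional.
\item[(ii)] If $\cL/\varpi$ has dimension one and $(\cL/\varpi)^\loc\cong\Mbar$, then $\check\cL$ is isomorphic to a lattice in $\cM$.
\end{itemize}
\end{lem}
\begin{proof}
In (i) we have $\Ext^1_\Lambda(\cL,\Mbar)=\Ext^1_{\Lbar}(\cL/\varpi,\Mbar)=0$ by Proposition \ref{rigid}. So $\cL\to\Mbar$ lifts successively to each $\cM/\varpi^n$, and hence to $\cM$. The lift is injective modulo $\varpi$, so it is injective with torsion free cokernel. Since $\cL/\varpi$ is Cohen--Macaulay so is $\cL$, and this gives the assertions on duality. If $\cL'\subset\cL$ is non-zero with torsion free quotient, then $\cL'/\varpi$ is a lattice inside $\cL/\varpi$. So $\cL/\cL'$ has finite rank over $\OO$.

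In (ii) the module $\cL$ has grade $2$. So $\check\cL$ is non-zero and $\OO$-torsion free, and $\check\cL/\varpi$ embeds in the lattice $(\cL/\varpi)\check{\ }$. Now apply (i).
\end{proof}

\begin{lem}\label{lift}
Let $\cL$ be a lattice in $\cM$ with reduction $M$, and let $I=I_\pi$ with $\pi$ non-special. Assume that either
\begin{itemize}
\item[(a)] $\HH^0_I(M)\ne0$ and $\HH^1_I(M)=0$, or
\item[(b)] $\cork\HH^0_I(M)>\cork\HH^1_I(M)$.
\end{itemize}
Then there is a non-zero map $\Sd(\widetilde I[\pp])\to\cL$, where $\pp\subset\cZ$ is the preimage of some maximal ideal of $\cZ[1/p]$.
\end{lem}
\begin{proof}
An element of $\WW(\widetilde I)$ defines a map $\Sd(\widetilde I)\to\cM_\infty$. A non-zero element gives a non-zero map. Indeed, for $\pi'\subset\widetilde I$ of finite length, $D^1$ acts trivially on the cokernel of $\Sd(\widetilde I)\to\Sd(\pi')$, which is therefore finite. Let $\Xi$ be the kernel of
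$$\WW(\widetilde I)\to\Hom^{\mathrm{cont}}_\Lambda\bigl(\Sd(\widetilde I),(\cM/\cL)\otimes_\OO L/\OO\bigr).$$
The source is divisible, since $\WW$ is exact. As $\Sc^0(\widetilde I)=0$ we have $\Sd(\widetilde I)/\varpi=\Sd(I)$, so on $\varpi$-torsion we recover the middle map of \eqref{H01}. The snake lemma gives
$$\Xi[\varpi]=\HH^0_I(M),\qquad\Xi/\varpi\hookrightarrow\HH^1_I(M).$$
In case (a), $\Xi$ is non-zero and divisible. If $\Xi$ were killed by a power of $\varpi$, then $\Xi[\varpi]$ and $\Xi/\varpi$ would have the same corank, which is impossible in case (b). So in both cases $\Xi$ has unbounded exponent.

By (P1), $\WW(\widetilde I)^\vee$ is finitely generated over $\cZ$, and hence so is $\Xi^\vee$. Thus $\Xi^\vee[1/p]\ne0$. We choose a maximal ideal in its support, with preimage $\pp$. Then $\Xi[\pp]$ contains a copy of $L/\OO$, which defines a non-zero map $\Sd(\widetilde I)/\pp\to\cL$.

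Generators of $\pp$ give an exact sequence $0\to\widetilde I[\pp]\to\widetilde I\to\widetilde I^m\to Y\to0$. It shows that $\Sc^1(\widetilde I[\pp])$ injects into $\Sc^1(\widetilde I)[\pp]$, and that the cokernel is contained in $\Sc^0(Y)$, on which $D^1$ acts trivially. The module $\cL$ has no non-zero $D^1$-invariants, as $M$ has no finite submodule. So our map factors through $\Sd(\widetilde I[\pp])$.
\end{proof}

By (P1) the $\varpi$-torsion of $\widetilde I[\pp]$ has finite length. So $\widetilde I[\pp]^\vee[1/p]$ is the dual of an admissible unitary Banach space representation $\Pi_\pp$ of finite length, and $\Sd(\widetilde I[\pp])[1/p]$ is the dual of $\Shat^1(\Pi_\pp)$.

\begin{proof}[Proof of Theorem \ref{thm_B}]
Let $\cL_0$ be the Schikhof dual of $\mathrm B^0$.

Assume (ii). Applying Lemma \ref{embed} twice, we see that the bidual $\cL$ of $\cL_0$ is a lattice in $\cM$. Since $\Lambda$ is Auslander regular of dimension $4$, the map $\cL_0\to\cL$ has finite cokernel. As $\mathrm B$ is irreducible it is also injective. This proves (iii).

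Assume (iii), and let $M=\cL/\varpi$. We claim that there are a lattice $\cL'$ and non-zero maps
$$\cL\to\cL'\leftarrow\Sd(\widetilde I[\pp])$$
for some $\widetilde I$ and $\pp$. There are three cases.

Suppose first that $\ind_\theta(M)=0$ for all $\theta$. Then $M^-$ is balanced, and so $M^-=M_\pi$ by Theorem \ref{thm_C}. By Proposition \ref{unobstructed}, condition (a) of Lemma \ref{lift} holds for $I_\pi$. So the claim holds with $\cL'=\cL$.

Suppose next that $\ind_\theta(M)>0$ for some $\theta$, and take a test representation for $\theta$. By Lemma \ref{index} condition (b) holds, and again we may take $\cL'=\cL$.

Suppose finally that $\ind_\theta(M)<0$. Then the second case applies to $\check\cL$, and after enlarging $L$ we may assume that $\cZ/\pp=\OO$. By \eqref{eigen} and Lemma \ref{embed}, $\Sd(\widetilde I[\pp])$ is then the direct sum of two lattices with balanced reduction. One of them, say $\cL_1$, has a non-zero map to $\check\cL$. Dually there is a non-zero map from $\cL$ to $\cL':=\check\cL_1$. The reduction of $\cL'$ has all indices zero, so the first case applies to it. This proves the claim.

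By Lemma \ref{embed}(i) the images of the two maps have finite codimension in $\cL'[1/p]$, and so they intersect. Since $\cL[1/p]$ is irreducible, it is contained in the image of $\Sd(\widetilde I[\pp])[1/p]$. Hence $\mathrm B$ is a subquotient of $\Shat^1(\Pi_\pp)$. After enlarging $L$ the constituents of $\Pi_\pp$ are absolutely irreducible, and the long exact sequence gives (i).

Assume (i), and let $\Theta$ be a unit ball in $\Pi$. By \cite{image} the representation $\Theta/\varpi$ has finite length, and $r:=r(\Theta/\varpi)\le2$. For a subquotient of $\Shat^1(\Pi)$, consider the constituents of the reduction of a unit ball in the quotient category. They do not depend on the unit ball, and they are additive in exact sequences. For $\Shat^1(\Pi)$ itself they are $r$ copies of the simple object $\cA[\varpi]$, by Proposition \ref{rigid} and the finiteness of $\Sc^0(\Theta/\varpi)$ and $\Sc^2(\Theta/\varpi)$. So (ii) holds if $r=1$. If $r=2$, then it is enough to find a closed subrepresentation of $\Shat^1(\Pi)$ whose reduction has length one.

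We first show that $G_{\Qp}$ does not act by scalars on $\WW(\Theta/\varpi)$, for a suitable $\Theta$. If $\Theta/\varpi$ is supersingular this is Lemma \ref{global}(ii). Otherwise $\Theta/\varpi$ has the same infinite dimensional constituents as $\pi\oplus\check\pi$, for a principal series $\pi$. If $\pi\not\cong\check\pi$ then we use Proposition \ref{units}(i). If $\pi\cong\check\pi$ then, since $\Pi$ is irreducible, Ribet's argument lets us choose $\Theta$ such that $\Theta/\varpi$ is a non-split extension. By \cite[\S9]{image} this extension is induced from a non-trivial deformation of the character of $B$ to $k[x]/x^2$, and Proposition \ref{units}(i) applies again.

So, after enlarging $L$, there are $\gamma\in G_{\Qp}$ and $\lambda\in\OO$ such that $\gamma-\lambda$ has rank one on the free module $\varprojlim_n\WW(\Theta/\varpi^n)$ of rank two. By Theorem \ref{structure} the cokernel of $\gamma-\lambda$ on $\Sd(\Theta/\varpi^n)$ has length $n+O(1)$ in the quotient category. Hence the kernel of $\gamma-\lambda$ on $\Shat^1(\Pi)$ has reduction of length one.
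\end{proof}

\end{document}
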